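\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\lref}[1]{Lemma~\ref{#1}}
\newcommand{\tref}[1]{Theorem~\ref{#1}}
\def\R{\mathbb R}
\def\ve{\varepsilon} \def\la{\langle} \def\ra{\rangle}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Holonomy and the Margulis Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Margulis lemma under a lower Ricci curvature bound
with an effective constant, singly exponential in a power of the
dimension.
\end{abstract}

\maketitle

\section*{Introduction}

For a motion $x=(A,b):v\mapsto Av+b$ of $\R^k$, put
\begin{equation}\label{e:norm}
  \|x\|=\|A-I\|_{\rm op}+|b| .
\end{equation}
If $\|x\|$ is small, then $\|x^2\|$ is almost twice as large.
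The commutator of two small motions is much smaller than either of
them. In a discrete group of motions, iterated commutators of small
elements therefore die out, and these elements generate a nilpotent
group. Counting in $O(k)$ shows that small elements are plentiful.
This is the classical route to Bieberbach's theorem, and every
constant along it can be written down.

Gromov conjectured that the fundamental group of a closed
$n$-manifold with $\Ric\ge-(n-1)$ is virtually nilpotent as soon as
the diameter is less than some $\ve(n)>0$, see \cite{Gr2}. For a
lower bound on sectional curvature this was proved by Fukaya and
Yamaguchi \cite{FY} and refined in \cite{KPT}. The general case is a
theorem of Kapovitch and Wilking \cite{KW}, which builds on work of
Cheeger and Colding \cite{CC}. A second proof is due to Breuillard,
Green and Tao \cite{BGT}. All these proofs argue by contradiction,
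through Gromov--Hausdorff limits or ultraproducts, and they leave
open the problem of finding an admissible value of $\ve(n)$.
We solve this problem here.

Throughout, $n\ge2$ and manifolds are connected. A group is
{\em finite-by-nilpotent} if it has a finite normal subgroup with
nilpotent quotient. The centralizer of that subgroup is nilpotent
and has finite index, so such a group is virtually nilpotent.

\begin{thm}\label{t:closed}
There is an absolute constant $a$ with the following property.
If $M$ is a closed Riemannian $n$-manifold with
\begin{equation*}
  \Ric_M\ge-(n-1) \quad\text{and}\quad \diam M\le n^{-an^2},
\end{equation*}
then $\pi_1(M)$ has a finite-by-nilpotent subgroup of index at most
$n^{an^2}$. In particular, $\pi_1(M)$ is virtually nilpotent.
\end{thm}

In \tref{t:closed} we are free to choose the base point. In the
Margulis lemma proper it is prescribed, and this costs one more
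factor $n$ in the exponent.

\begin{thm}\label{t:margulis}
There is an absolute constant $b$ with the following property.
Let $X$ be a complete Riemannian $n$-manifold with $\Ric_X\ge-(n-1)$,
and let $p\in X$. If a discrete group $\Gamma$ of isometries of $X$
is generated by elements $g$ with
\begin{equation*}
  d(gp,p)\le n^{-bn^3},
\end{equation*}
then $\Gamma$ has a finite-by-nilpotent subgroup of index at most
$n^{bn^3}$.
\end{thm}

\noindent
No limit spaces occur in the proofs, and $a$ and $b$ can be computed
from them. Some dependence on $n$ is necessary: by an observation of
M.~Kapovich, the Margulis constant of hyperbolic $n$-space is
$O(n^{-1/2})$, see \cite{Be}.

Explicit constants are classical for two-sided bounds on sectional
curvature \cite{Gr1,BK}. The finitary polynomial growth theorem of
Shalom and Tao \cite{ST} is also effective. To apply it, one needs a
bound on the number of short loops, and hence a non-collapsing
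assumption as in \cite{We}. Xu \cite{Xu} obtained an explicit local
bound on the number of generators. As far as we know, no effective
$\ve(n)$ was available in the collapsed case, even under a lower
bound on sectional curvature. We do not make all of \cite{KW}
effective. That paper also bounds the nilpotency length, which we do
not, and the index of a nilpotent subgroup, which we obtain only for
torsion-free groups.

One step of our proof resembles the method of Ballmann, Br\"uning and Carron
\cite{BBC}. They use the Bochner formula to turn an integral bound
for the derivative of a section into a pointwise bound, and then
integrate along short loops to control the holonomy. We apply a similar estimate
to $u\circ g-Au$, where $u$ is a suitable harmonic map to $\R^k$,
$g$ is a deck transformation and $A$ is a matrix. The outcome is
that the holonomy of $u$ along short loops consists of Euclidean
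motions, up to an explicit error. The construction of $u$ is a
quantitative version of the successive splittings of Cheeger and
Colding. The idea of letting the group act on a finite dimensional
space of harmonic functions goes back to Kleiner \cite{Kl}.

The error just mentioned is additive, so it hides very short loops.
To reach these we use the argument of Gleason \cite{Gl}, in the form
given to it in \cite[Section 8]{BGT} and \cite{Ta}. Our approximate
holonomy replaces the Lie group which \cite{BGT} obtains from an
ultraproduct.

\section*{An a priori estimate}

A discrete group of isometries of a compact manifold is finite.
We may thus assume from now on that $X$ is complete and non-compact,
of dimension $n$, with $\Ric_X\ge-(n-1)$. The curvature bound
persists when a ball of radius $r\le1$ is scaled to unit size.

The letter $C$ denotes absolute constants, and $s\lesssim t$ means
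$s\le n^{Cn}t$. We write $[f]_B$ for the mean value of $f$ over $B$,
and $\Delta=\operatorname{tr}\nabla^2$. By the Bishop--Gromov
inequality,
\begin{equation}\label{e:vol}
  \vol B_r(x)\le(Cr/s)^n\vol B_s(x) \qquad (0<s\le r\le10).
\end{equation}
We will use this freely to compare mean values over different balls.
For $F\ge0$ and $r\le1$, the segment inequality
\cite[Theorem 2.11]{CC} gives
\begin{equation}\label{e:seg}
  \Big[\int_{\gamma_{yz}}F\Big]_{(y,z)\in B_r(x)\times B_r(x)}
  \le C^n r\,[F]_{B_{2r}(x)} .
\end{equation}
Here $\gamma_{yz}$ is the minimal geodesic from $y$ to $z$, which is
unique for almost all pairs. The constant has the form $C^n$ because
it is made up of ratios of volumes of spheres and balls of radii $t$
and $t/2$, $t\le2$, in hyperbolic space. In particular,
\begin{equation}\label{e:poin}
  \big[\,|f-[f]_{B_r(x)}|\,\big]_{B_r(x)}
  \lesssim r\,[\,|\nabla f|\,]_{B_{2r}(x)} .
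\end{equation}

In \cite{BBC}, pointwise bounds come from Moser iteration. We use
the maximum principle instead, as in \cite{CY}, because this makes
the dependence on $n$ easier to follow.

\begin{lem}\label{l:apriori}
Let $h$ be harmonic on $B=B_r(x)$, $r\le1$, and let $t\ge0$. Then
\begin{gather}
  |\nabla h|(x)\le C\sqrt n\,r^{-1}\sup_B|h| , \label{e:a1}\\
  [\,|\nabla^2h|\,]_{B_{3r/4}(x)}\lesssim r^{-1}\sup_B|\nabla h| ,
  \label{e:a2}\\
  |\nabla h|(x)\le C\sqrt n\,t+n^{Cn}\,[(|\nabla h|-t)_+]_B .
  \label{e:a3}
\end{gather}
\end{lem}

\begin{proof}
Scale so that $r=1$, and let $\chi=((7/8)^2-d(x,\cdot)^2)_+$.
Then $|\nabla\chi|\le2$, and Laplacian comparison gives
$\Delta\chi^2\ge-Cn$ as distributions. By the Bochner formula,
$\Delta|\nabla h|^2\ge2|\nabla^2h|^2-2n|\nabla h|^2$. Hence
\begin{align*}
  \Delta(\chi^2|\nabla h|^2)
  &\ge2\chi^2|\nabla^2h|^2-16\chi|\nabla^2h||\nabla h|
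    -Cn|\nabla h|^2\\
  &\ge\chi^2|\nabla^2h|^2-Cn|\nabla h|^2 .
\end{align*}
Integration yields \eqref{e:a2}. Since $\Delta h^2=2|\nabla h|^2$,
the function $\chi^2|\nabla h|^2+Cnh^2$ is subharmonic, and the
maximum principle yields \eqref{e:a1}.

Let $m=[(|\nabla h|-t)_+]_B$. By \eqref{e:seg}, there is a point $y$
such that $f=h-h(y)$ satisfies
\begin{equation}\label{e:a4}
  [(|f|-t)_+]_{B_{1/2}(x)}\lesssim m .
\end{equation}
Suppose that $x_0\in B_{1/4}(x)$ and $|f(x_0)|>4t$.
Put $r_j=2^{-j/n}/(10n)$, so that $\sum_{j\ge0}r_j\le1/5$. As long as
possible, choose $x_{j+1}\in B_{r_j}(x_j)$ with
$|f(x_{j+1})|>2|f(x_j)|$. Since $f$ is bounded on $B_{1/2}(x)$, this
stops at some $x_j$. Then $|f|\le2|f(x_j)|$ on $B_{r_j}(x_j)$.
By \eqref{e:a1}, we have $|f|\ge|f(x_j)|/2$ on the ball of radius
$r_j/(C\sqrt n)$ about $x_j$. On this ball,
\begin{equation*}
  |f|-t\ge|f(x_j)|/4\ge2^{j-2}|f(x_0)| ,
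\end{equation*}
and its volume is $\gtrsim2^{-j}\vol B_{1/2}(x)$.
So \eqref{e:a4} gives $|f(x_0)|\lesssim m$. We have shown that
$|f|\le4t+n^{Cn}m$ on $B_{1/4}(x)$, and \eqref{e:a3} follows
from \eqref{e:a1}.
\end{proof}

\section*{Approximate holonomy}

We use two parameters,
\begin{equation*}
  s_0=n^{-c_0} \quad\text{and}\quad \theta=n^{-c_1n} ,
\end{equation*}
where $c_0$ and $c_1$ are large absolute constants. The first is
fixed in the proof of \lref{l:proper}, and the second is chosen last.
Constants written as $C$ depend on neither. The exponent hidden in
$\lesssim$ may depend on $c_0$, but not on $c_1$. We write
$O(\theta)$ for a quantity of norm $\lesssim\theta$.

Let $u:B_r(q)\to\R^k$ be harmonic, where $r\le1$, $k\ge0$ and
$u(q)=0$. Let $G=(\la\nabla u_i,\nabla u_j\ra)$ be its Gram matrix.
We call $u$ a {\em chart of rank $k$} if
\begin{equation}\label{e:chart}
  \big[\,|G-I|+r|\nabla^2u|\,\big]_{B_r(q)}\le\theta^2 .
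\end{equation}
A chart need not be injective. Since $G$ is invertible somewhere, we
have $k\le n$. Applying \eqref{e:a3} with $t=2$ to $\la v,u\ra$, for
unit vectors $v\in\R^k$, we get
\begin{equation}\label{e:lip}
  \|du\|_{\rm op}\le C\sqrt n \quad\text{on } B_{3r/4}(q) .
\end{equation}
Decompose tangent vectors as $\xi=\xi^\top+\xi^\perp$, where
$\xi^\top$ is the orthogonal projection to the span of the
$\nabla u_i$. Then
\begin{equation}\label{e:top}
  |\xi^\top|\le2|du(\xi)|+2|G-I|\,|\xi| .
\end{equation}
Indeed, the first term on the right suffices where $|G-I|\le1/2$, and
the second suffices elsewhere. We write $\nabla^\perp h$ for
$(\nabla h)^\perp$.

After scaling to $r=1$, we say that $u$ is {\em saturated} if
\begin{equation}\label{e:sat}
  [\,|\nabla^\perp h|\,]_{B_s(z)}\le\theta\sup_{B_{2s}(z)}|\nabla h|
\end{equation}
for all $z\in B_{1/10}(q)$, all $s\in[s_0,1/4]$ and all harmonic
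functions $h$ on $B_{2s}(z)$.

\begin{lem}\label{l:exist}
Every unit ball in $X$ contains a ball of radius at least
$\theta^{7n}$ which carries a saturated chart.
\end{lem}

\begin{proof}
The unit ball carries a chart of rank $0$, and ranks are at most $n$.
It is therefore enough to prove the following. If a chart $u$ of rank
$k$ on $B_1(q)$ is not saturated, then some ball of radius
$\sigma=\theta^7$ in $B_1(q)$ carries a chart of rank $k+1$.

Let $z,s,h$ violate \eqref{e:sat}, with $\sup|\nabla h|=1$. Then
$|\nabla^\perp h|\ge\theta/2$ on a proportion at least $\theta/2$
of $B_s(z)$. By \eqref{e:chart}, we have $|G-I|>1/2$ only on a
proportion $\lesssim\theta^2$. Hence the set
\begin{equation*}
  E=\{x\in B_s(z): |\nabla^\perp h|\ge\theta/2,\ |G-I|\le1/2\}
\end{equation*}
has volume at least $\frac\theta4\vol B_s(z)$.

Let $v=(u,h)$ and let $G_v$ be its Gram matrix. At a point of $E$,
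suppose that $\sum\alpha_i\nabla u_i+\beta\nabla h$ has length $m$.
Then $|\beta|\le2m/\theta$ and $|\alpha|\le\sqrt2(m+|\beta|)$.
Thus $G_v\ge\theta^2/64$ on $E$. Moreover, \eqref{e:a2},
\eqref{e:chart} and \eqref{e:lip} give $|\nabla v|\lesssim1$ on
$B_{3s/2}(z)$ and $[\,|\nabla^2v|\,]_{B_{3s/2}(z)}\lesssim1$.

Choose a maximal $\sigma$-separated set $\{y_j\}$ in $E$. The balls
$B_\sigma(y_j)$ cover $E$. The balls $B_{2\sigma}(y_j)$ lie in
$B_{3s/2}(z)$ and have multiplicity at most $C^n$. So
\begin{equation*}
  \sum_j\int_{B_{2\sigma}(y_j)}(1+|\nabla^2v|)
  \lesssim\vol B_s(z)
  \lesssim\theta^{-1}\sum_j\vol(E\cap B_\sigma(y_j)) .
\end{equation*}
The same inequality holds between the terms for some $y=y_j$.
Then $E$ fills a proportion $\gtrsim\theta$ of $B_\sigma(y)$, and
$[\,|\nabla^2v|\,]_{B_{2\sigma}(y)}\lesssim\theta^{-1}$.
For $\bar G=[G_v]_{B_\sigma(y)}$ we conclude, using \eqref{e:poin},
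that
\begin{equation*}
  \bar G\gtrsim\theta^3 \quad\text{and}\quad
  [\,|G_v-\bar G|\,]_{B_\sigma(y)}\lesssim\sigma\theta^{-1} .
\end{equation*}
For the map $\bar G^{-1/2}(v-v(y))$ on $B_\sigma(y)$, the left hand
side of \eqref{e:chart} is therefore
$\lesssim\sigma\theta^{-4}=\theta^3$. If $c_1$ is large, this map is
a chart.
\end{proof}

In the next two lemmas, $u$ is a saturated chart on $B_1(q)$, and
$B_r=B_r(q)$. For an isometry $g$ of $X$ we put $|g|=d(gq,q)$. We
give the space of affine maps $(A,b)$ of $\R^k$ the norm
$\|A\|_{\rm op}+|b|$.

\begin{lem}\label{l:hol}
To each isometry $g$ with $|g|\le1/50$ one can assign a motion
$\rho(g)$ of $\R^k$, with $\rho(1)=1$, such that
\begin{equation}\label{e:hol}
  u(gx)=\rho(g)u(x)+O(\theta) \quad\text{for } x\in B_{1/8} .
\end{equation}
If $|g|,|h|\le1/100$, then $\rho(gh)=\rho(g)\rho(h)+O(\theta)$.
\end{lem}

\begin{proof}
The map $v=u\circ g$ is harmonic on $B_{1/2}$. There we have
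$|\nabla v|\lesssim1$ and
$[\,|\nabla^2v|\,]_{B_{1/2}}\lesssim\theta^2$. Put
\begin{equation*}
  P=(\la\nabla v_i,\nabla u_j\ra), \quad A=[P]_{B_{1/4}},
  \quad w=v-Au .
\end{equation*}
By \eqref{e:poin}, $[\,|P-A|\,]_{B_{1/4}}\lesssim\theta^2$.
Furthermore, $|\nabla w|\lesssim1$,
$\nabla^\perp w_i=\nabla^\perp v_i$ and
$(\la\nabla w_i,\nabla u_j\ra)=P-AG$. By \eqref{e:top},
\begin{equation*}
  |\nabla w|\lesssim\sum_i|\nabla^\perp v_i|+|P-A|+|G-I|
  \quad\text{on } B_{1/4} .
\end{equation*}
Now \eqref{e:sat}, with $z=q$ and $s=1/4$, shows that
$[\,|\nabla w|\,]_{B_{1/4}}\lesssim\theta$. By \eqref{e:a3} with
$t=0$, we get $|\nabla w|\lesssim\theta$ everywhere on $B_{1/8}$.
Integration along geodesics from $q$ gives
\begin{equation*}
  u(gx)=Au(x)+u(gq)+O(\theta) \quad\text{on } B_{1/8} .
\end{equation*}
We also have $G\circ g=AGA^t+O(\theta)$ on $B_{1/8}$, and taking mean
values gives $AA^t=I+O(\theta)$. So $A$ is within $O(\theta)$ of an
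orthogonal matrix, and \eqref{e:hol} follows.

Let $(A',b')=\rho(gh)-\rho(g)\rho(h)$. By \eqref{e:hol}, we have
$A'u+b'=O(\theta)$ on $B_{1/10}$. At $q$ this says $b'=O(\theta)$.
By \eqref{e:a1}, $A'du=O(\theta)$ on $B_{1/20}$. This ball contains
a point with $|G-I|\le1/2$, and so $A'=O(\theta)$.
\end{proof}

The next lemma ensures that $\rho$ notices when an orbit starts to
move away from $q$.

\begin{lem}\label{l:proper}
There is a number $\mu=1/(C\sqrt n)\le1/2$ such that $|u(y)|\ge2\mu$
whenever $1/1000\le d(q,y)\le1/100$.
\end{lem}

\begin{proof}
Put $s=s_0$ and $\tau=s^2$, and note that $\tau^{-n}\lesssim1$.
By \eqref{e:seg} and \eqref{e:chart}, there is a unit speed minimal
geodesic $\gamma:[0,l]\to B_{1/2}$ from $B_\tau(q)$ to $B_\tau(y)$
with $\int_\gamma|\nabla^2u|\lesssim\theta$. Its length is
$l\ge1/2000$, and $(u\circ\gamma)'$ is constant up to $O(\theta)$.
By \eqref{e:lip},
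\begin{equation}\label{e:slope}
  |(u\circ\gamma)'|\le C(|u(y)|+\sqrt n\,\tau)+O(\theta) .
\end{equation}

We construct a harmonic function which grows along $\gamma$ near
$z=\gamma(l/2)\in B_{1/10}$. Let
\begin{equation*}
  b_+=d(\gamma(0),\cdot)-l/2, \qquad b_-=d(\gamma(l),\cdot)-l/2 .
\end{equation*}
Then $b_++b_-\ge0$, with equality on $\gamma$. On $B=B_{4s}(z)$ we
have $|b_\pm|\le4s$ and $\Delta b_\pm\le\kappa$ weakly, where
$\kappa=Cn$. We may assume that $4\kappa s\le1$. The functions
$\phi_\pm=(1-e^{-\kappa b_\pm})/\kappa$ are then superharmonic on $B$
and satisfy
\begin{equation*}
  b_\pm-16\kappa s^2\le\phi_\pm\le b_\pm .
\end{equation*}
Let $h$ be harmonic on $B$ with $h-b_+\in W^{1,2}_0(B)$. The maximum
principle gives $|h|\le4s$ and $\pm h\le\phi_\pm+16\kappa s^2$. Hence
\begin{equation}\label{e:barrier}
  |h-b_+|\le16\kappa s^2 \quad\text{on } \gamma\cap B .
\end{equation}
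By \eqref{e:a1}, $|\nabla h|\le C\sqrt n$ on $B_{2s}(z)$.
Therefore \eqref{e:sat} gives
$[\,|\nabla^\perp h|\,]_{B_s(z)}\lesssim\theta$.

Let $z_\pm=\gamma(l/2\pm s/4)$. By \eqref{e:seg} for $B_{s/2}(z)$,
there is a unit speed minimal geodesic $c$ in $B_s(z)$ from
$B_\tau(z_-)$ to $B_\tau(z_+)$ with
\begin{equation*}
  \int_c\big(|\nabla^2u|+|G-I|+|\nabla^\perp h|\big)\lesssim\theta .
\end{equation*}
As $(u\circ c)'$ is constant up to $O(\theta)$, we obtain from
\eqref{e:lip} and \eqref{e:slope} that
\begin{align*}
  \int|(u\circ c)'|
  &\le|u(z_+)-u(z_-)|+C\sqrt n\,\tau+O(\theta)\\
  &\le Cs|u(y)|+C\sqrt n\,\tau+O(\theta) .
\end{align*}
By \eqref{e:top} for $\xi=c'$,
\begin{equation*}
  |(h\circ c)'|\le|\nabla^\perp h|
  +C\sqrt n\,\big(|(u\circ c)'|+|G-I|\big) .
\end{equation*}
On the other hand, \eqref{e:barrier} and the bound for $|\nabla h|$
show that $h$ increases by at least $s/2-Cns^2$ along $c$. We
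integrate the last inequality, divide by $s$, and get
\begin{equation*}
  1/2\le C\sqrt n\,|u(y)|+Cns+O(\theta) .
\end{equation*}
Fix $c_0$ so that $Cns\le1/8$ and the earlier smallness conditions
on $s$ hold. For large $c_1$ the last term is at most $1/8$ as well,
and the claim follows.
\end{proof}

\section*{A commutator estimate}

This section is purely group theoretic. Let $\Gamma$ be a group and
let $\ell:\Gamma\to[0,1]$ satisfy $\ell(1)=0$ and
$\ell(g^{-1})=\ell(g)$. Put $S_t=\{g:\ell(g)\le t\}$. For $\eta\ge0$
and an integer $D\ge2$, consider the conditions
\begin{align}
  &\ell(gh)\le\ell(g)+\ell(h)+\eta
    &&\text{for all } g,h, \label{e:g1}\\
  &\ell(g^2)\ge\tfrac32\ell(g)-\eta
    &&\text{for } g\in S_{1/2}, \label{e:g2}\\
  &\ell(h^{-1}gh)\le2\ell(g)+\eta
    &&\text{for all $g$ and } h\in S_{1/2}, \label{e:g3}\\
  &\#S_{1/2}\le2^D\,\#S_{1/40}<\infty . \label{e:g4}
\end{align}
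The following lemma is a variant of \cite[Theorem 8.1]{BGT}. We give
the proof because we need constants which are polynomial in $D$
rather than in $2^D$.

\begin{lem}\label{l:gleason}
There is an absolute constant $c_2>0$ with the following property.
If \eqref{e:g1}--\eqref{e:g4} hold and $\eta\le t:=c_2D^{-5}$, then
$S_t$ generates a finite-by-nilpotent group.
\end{lem}

\begin{proof}
We may assume that $\eta\le1/100$. Put $S=S_{1/20}$, so that
$S^5\subset S_{1/2}$. Let $e(g)=1/m$, where $m$ is the least positive
integer with $g^m\notin S$, and let $e(g)=0$ if there is none. Then
$e(g^{-1})=e(g)\le1$, and $e(g)<1$ if and only if $g\in S$.

Let $m>0$ be real and suppose that $g^j\in S_{1/2}$ for $0\le j<m$.
We claim that
\begin{equation}\label{e:trap}
  \ell(g^i)\le\sqrt{i/m}+2\eta \quad\text{for all } i\ge0,
  \qquad\text{and}\qquad e(g)\le C/m .
\end{equation}
For $1\le i<m$, let $j$ be minimal with $2^ji\ge m$. Applying
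\eqref{e:g2} $j$ times gives $(3/2)^j(\ell(g^i)-2\eta)\le1$. Since
$3/2>\sqrt2$, the first inequality follows. It is trivial for the
other $i$. It shows that $g^i\in S$ for $i\le m/1200$, which gives
the second. From \eqref{e:g3} and \eqref{e:trap} we get
\begin{equation}\label{e:conj}
  e(h^{-1}gh)\le Ce(g) \quad\text{for } h\in S_{1/2} .
\end{equation}

For a function $\phi$ on $\Gamma$, put
$\partial_g\phi(x)=\phi(g^{-1}x)-\phi(x)$. The quantity
$\|\partial_g\phi\|_\infty$ is subadditive in $g$. We need three
simple facts.

First, suppose that $\phi(1)=1$ and $\supp\phi\subset S^5$. Then
$\phi(g^j)>0$ for $j<1/\|\partial_g\phi\|_\infty$, and so
\eqref{e:trap} gives
\begin{equation}\label{e:detect}
  e(g)\le C\|\partial_g\phi\|_\infty .
\end{equation}

Second, let $\phi=\nu*\psi$, that is,
$\phi(x)=\sum_y\nu(y)\psi(y^{-1}x)$. Then
\begin{equation}\label{e:conv}
  \partial_h\partial_g\phi(x)
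  =\sum_y\partial_g\nu(y)\,(\partial_{y^{-1}hy}\psi)(y^{-1}x) .
\end{equation}

Third, let $f\ge0$ be supported in $S_{1/2}$, with $f\ge1$ on
$S_{1/40}$. By H\"older's inequality and \eqref{e:g4}, we have
$\sum f^{D-1}\le2\sum f^D$. Since
$|\alpha^D-\beta^D|\le D|\alpha-\beta|(\alpha^{D-1}+\beta^{D-1})$
for $\alpha,\beta\ge0$, the probability measure $\nu_f=f^D/\sum f^D$
satisfies
\begin{equation}\label{e:power}
  \|\partial_g\nu_f\|_1\le4D\|\partial_gf\|_\infty .
\end{equation}

We now show that $e$ is subadditive up to a factor. For $\ve\ge0$,
let $e_\ve=e+\ve$, and let $\lambda_\ve(g)$ be the infimum of
$\sum e_\ve(g_i)$ over all factorizations $g=g_1\cdots g_j$, $j\ge0$.
Then $\lambda_\ve$ is symmetric and subadditive. Fix $\ve>0$ and let
$L$ be the least non-negative number with $e\le L\lambda_\ve$. It is
at most $1/\ve$. For $i=1,2$, put
\begin{equation}\label{e:psi}
  \psi_i(x)=\max_{y\in S^i}\big(1-L\lambda_\ve(xy^{-1})\big)_+ .
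\end{equation}
Then $\psi_i=1$ on $S^i$, $\supp\psi_i\subset S^{i+1}$ and
$\|\partial_g\psi_i\|_\infty\le Le_\ve(g)$. Let $f=(2-40\ell)_+$ and
$\phi=\nu_f*\psi_1$. This function has values in $[0,1]$, is
supported in $S^3$, and satisfies $\phi(1)=1$.

Let $0<\alpha\le1/100$, $g\in\Gamma$ and
$m=\lceil\alpha^2/e_\ve(g)\rceil$. By \eqref{e:trap}, applied with
$1/e_\ve(g)$ in place of $m$, we have $\ell(g^j)\le\alpha+2\eta$ for
$0\le j<m$. In particular, these powers lie in $S$.
By \eqref{e:g1}, \eqref{e:conj}, \eqref{e:conv} and \eqref{e:power},
\begin{equation*}
  \|\partial_g\partial_{g^j}\phi\|_\infty
  \le CD(\alpha+\eta)Le_\ve(g) \qquad (0\le j<m).
\end{equation*}
The identity
$m\partial_g=\partial_{g^m}-\sum_{j<m}\partial_g\partial_{g^j}$
now gives
\begin{equation*}
  \|\partial_g\phi\|_\infty
  \le\big(\alpha^{-2}+CD(\alpha+\eta)L\big)e_\ve(g) .
\end{equation*}
By subadditivity, we may replace $e_\ve$ by $\lambda_\ve$ on the
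right. From \eqref{e:detect} and the minimality of $L$ we obtain
\begin{equation*}
  L\le C\alpha^{-2}+CD(\alpha+\eta)L .
\end{equation*}
Take for $\alpha$ a small absolute multiple of $1/D$. If $c_2$ is
small, the last term is at most $L/2$. Hence $L\le CD^2$,
independently of $\ve$. Letting $\ve\to0$, we get
$e\le CD^2\lambda_0$.

Next we define $\psi_1,\psi_2$ by \eqref{e:psi} with $\ve=0$ and
$L=CD^2$, and put $\phi=\nu_{\psi_1}*\psi_2$. Then $\phi(1)=1$ and
$\supp\phi\subset S^5$. For $g,h\in S$, it follows from
\eqref{e:conj}, \eqref{e:conv} and \eqref{e:power} that
\begin{equation*}
  \|\partial_h\partial_g\phi\|_\infty\le CDL^2e(g)e(h) .
\end{equation*}
For $[g,h]=g^{-1}h^{-1}gh$ we have
$\|\partial_{[g,h]}\phi\|_\infty
=\|\partial_g\partial_h\phi-\partial_h\partial_g\phi\|_\infty$.
So \eqref{e:detect} yields
\begin{equation}\label{e:comm}
  e([g,h])\le CD^5e(g)e(h) \quad\text{for } g,h\in S .
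\end{equation}
This estimate has no additive error.

The set $H=\{e=0\}=\{\lambda_0=0\}$ is a subgroup of $\Gamma$. It is
finite since it lies in $S$, and $S$ normalizes it by \eqref{e:conj}.
For $g\in S_t$ we have $\ell(g^j)\le2jt$, and hence $e(g)\le40t$.
If $c_2$ is small, then \eqref{e:comm} shows by induction that
\begin{equation*}
  e\big([\ldots[[g_1,g_2],g_3],\ldots,g_j]\big)\le2^{-j}
  \quad\text{for } g_1,\ldots,g_j\in S_t .
\end{equation*}
Since $S$ is finite, $e$ takes only finitely many values. So for
large $j$, all these commutators lie in $H$. Thus the group $\Gamma'$
generated by $S_t$ is nilpotent modulo $H\cap\Gamma'$.
\end{proof}

\section*{Proof of \tref{t:closed}}

Both theorems follow from a statement about well chosen base points.

\begin{thm}\label{t:local}
There is an absolute constant $c_3$ such that every unit ball in $X$
contains a point $q$ with the following property. Each discrete group
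$\Gamma$ of isometries of $X$ has a finite-by-nilpotent subgroup
$\Gamma'$ such that the set
\begin{equation*}
  \{g\in\Gamma: d(gq,q)\le n^{-c_3n^2}\}
\end{equation*}
meets at most $n^{c_3n^2}$ left cosets of $\Gamma'$.
\end{thm}

\begin{proof}
By \lref{l:exist}, the unit ball contains a ball $B_r(q)$ with
$r\ge n^{-7c_1n^2}$ which carries a saturated chart $u$. Scale it to
unit size. It suffices to find $\Gamma'$ such that
\begin{equation*}
  U=\{g\in\Gamma:|g|\le1/1000\}
\end{equation*}
meets at most $n^{Cn^2}$ of its left cosets. The set $U$ is finite
because $\Gamma$ is discrete. With the notation of \eqref{e:norm} and
of Lemmas \ref{l:hol} and \ref{l:proper}, put
\begin{equation*}
  \ell(g)=\min\big\{1,\
  \mu^{-1}\max(\|\rho(g)\|,\|\rho(g^{-1})\|)\big\}
  \quad\text{if } |g|\le1/100 ,
\end{equation*}
and $\ell(g)=1$ otherwise. By \lref{l:hol}, the two numbers in the
maximum differ by $O(\theta)$. If $\ell(g)<1$, then \eqref{e:hol}
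gives $|u(gq)|\le\mu+O(\theta)<2\mu$, and so $g\in U$ by
\lref{l:proper}. Consequently, $\ell$ is given by the displayed
formula on all products of at most three elements with $\ell<1$.

For motions $x,y$ of $\R^k$, direct computation shows that
\begin{gather*}
  \|xy\|\le\|x\|+\|y\|, \qquad \|x^2\|\ge(2-\|x\|)\|x\|, \\
  \|y^{-1}xy\|\le(1+\|y\|)\|x\| .
\end{gather*}
Conditions \eqref{e:g1} and \eqref{e:g3} are trivial if a value of
$\ell$ on their right hand side equals $1$. In all other cases we
apply these inequalities, \lref{l:hol} and $\mu\le1/2$. This proves
\eqref{e:g1}--\eqref{e:g3} with $\eta\lesssim\theta$.

Let $0<t\le1$. By \eqref{e:lip}, $\rho(U)$ lies in a ball of radius
$C\sqrt n$ in a normed space of dimension at most $2n^2$. So it is
covered by at most $(Cn/t)^{2n^2}$ sets of diameter at most
$\mu t/2$. If $\rho(g)$ and $\rho(h)$ lie in the same set, then
$\|\rho(g)^{-1}\rho(h)\|\le\mu t/2$. Hence
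$\ell(g^{-1}h)\le t/2+\eta$, after increasing $\eta\lesssim\theta$ if
necessary. For $t\ge2\eta$, the set $U$ is therefore covered by at
most $(Cn/t)^{2n^2}$ left translates of $S_t$.

Since $S_{1/2}\subset U$, the case $t=1/40$ gives \eqref{e:g4} with
$D=\lceil Cn^3\rceil$. Now let $t=c_2D^{-5}$, and fix $c_1$ so large
that $2\eta\le t$. By \lref{l:gleason}, the group $\Gamma'$ generated
by $S_t$ is finite-by-nilpotent. The set $U$ meets at most
$(Cn/t)^{2n^2}\le n^{Cn^2}$ of its left cosets.
\end{proof}

We use a standard counting argument. Let $T$ be a symmetric
generating set of a group $\Gamma$ with $1\in T$, let $\Gamma'$ be a
subgroup, and let $J\ge1$ be an integer. Then
\begin{equation}\label{e:index}
  \#(T^J\Gamma'/\Gamma')\le J
  \quad\Longrightarrow\quad [\Gamma:\Gamma']\le J .
\end{equation}
Indeed, the sets $T^j\Gamma'$, $0\le j\le J$, cannot all be
different. If $T^{j+1}\Gamma'=T^j\Gamma'$, then this set is invariant
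under $T$ and equals $\Gamma$.

\begin{proof}[Proof of \tref{t:closed}]
We may assume that $\Gamma=\pi_1(M)$ is infinite. Let $X$ be the
universal cover of $M$, and take $q$ and $\Gamma'$ from
\tref{t:local}. The group $\Gamma$ is generated by the set $T$ of all
$g$ with $d(gq,q)\le2\diam M$, see \cite{Gr2}.
Let $J=\lceil n^{c_3n^2}\rceil$. If $2J\diam M\le n^{-c_3n^2}$, then
$T^J$ meets at most $J$ left cosets of $\Gamma'$, and
\eqref{e:index} gives $[\Gamma:\Gamma']\le J$. So we may take
$a=2c_3+1$.
\end{proof}

\section*{Proof of \tref{t:margulis}}

Here the generators are short at $p$, but they need not be short at
the point $q\in B_1(p)$ given by \tref{t:local}. We therefore count
the possible positions of $gq$ as well.

Let $\Gamma'$ be as in \tref{t:local}, and put $r=n^{-c_3n^2}$ and
\begin{equation*}
  W=\{g\in\Gamma:d(gp,p)\le1\} .
\end{equation*}
Then $Wq\subset B_2(p)$. By \eqref{e:vol}, this ball is covered by at
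most $(C/r)^n$ sets of diameter at most $r$. If $gq$ and $hq$ lie in
the same set, then $d(g^{-1}hq,q)\le r$. By \tref{t:local}, the set
$W$ meets at most
\begin{equation*}
  J=\big\lceil(C/r)^n\,n^{c_3n^2}\big\rceil\le n^{bn^3}
\end{equation*}
left cosets of $\Gamma'$, where $b$ is an absolute constant.
By assumption, the set $T$ of all $g\in\Gamma$ with
$d(gp,p)\le n^{-bn^3}$ generates $\Gamma$. Since $T^J\subset W$, we
conclude from \eqref{e:index} that $[\Gamma:\Gamma']\le n^{bn^3}$.
\qed

\end{document}
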